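\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\N{\mathbb N}
\def\maE{\mathcal E}\def\maO{\mathcal O}
\def\Int{\operatorname{int}}

\begin{document}

\title{The Baum-Connes conjecture fails for topological foliations\\ with Hausdorff holonomy groupoid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a foliation of class $C^{\infty,0}$ on a closed manifold whose holonomy groupoid is Hausdorff and whose Baum-Connes map is not surjective. On an open manifold we obtain such a foliation with no holonomy at all. The main tool is an embedding theorem which transplants the Higson-Roe obstruction of a Cantor action to a topologically free action on a sphere.
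\end{abstract}

\section{Introduction}

This paper concerns the Baum-Connes conjecture for foliations \cite{BC, Connes}. Let a countable group $\Gamma$ act on a finite dimensional compact metrizable space $Y$. Benameur and Roy \cite{BR} placed the assembly map $\mu$ of the groupoid $Y\rtimes\Gamma$ in a periodic exact sequence
\begin{equation}\label{HR}
\cdots\to RK_0(Y\rtimes\Gamma)\xrightarrow{\ \mu\ }K_0(C(Y)\rtimes_r\Gamma)\to S_1(Y\rtimes\Gamma)\to RK_1(Y\rtimes\Gamma)\to\cdots
\end{equation}
The structure groups $S_*(Y\rtimes\Gamma)$ vanish exactly when the conjecture holds. The case that matters for foliations is that of a manifold $Y$ on which the action is \emph{topologically free}, meaning that the fixed set of every $\gamma\neq1$ has empty interior. Then $Y\rtimes\Gamma$ is the transverse holonomy groupoid of the suspended foliation, and it is Hausdorff.

Higson, Lafforgue and Skandalis \cite{HLS} disproved the conjecture for certain actions of Gromov's groups \cite{Gromov}, on spaces which are not manifolds. They also disproved it for smooth foliations, but their holonomy groupoids are not Hausdorff, and their argument depends on this. The coefficient-free conjecture for groups was recently disproved in \cite{OAI}. To obtain a holonomy groupoid from such a group one would still have to make it act on a manifold, and we do not use these examples. To our knowledge, no counterexample with Hausdorff holonomy groupoid was known in any regularity class. We give one in the class $C^{\infty,0}$ of \cite{Connes}, that is, smooth along the leaves and continuous transversally.

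\begin{thmA}
For suitable $g$ and $n$, the closed manifold $\Sigma_g\times S^n$ carries a two-dimensional foliation of class $C^{\infty,0}$ whose holonomy groupoid is Hausdorff and whose Baum-Connes map is not surjective, even rationally. It is the suspension of a topologically free action of a finitely generated group $\Gamma$ on $S^n$, and $S_1(S^n\rtimes\Gamma)$ contains an element of infinite order.
\end{thmA}

Some holonomy groups in this example have torsion. If the manifold is allowed to be open, holonomy can be removed altogether.

\begin{thmB}
There is a foliation of class $C^{\infty,0}$ on an open manifold, all of whose leaves have trivial holonomy, and whose Baum-Connes map is not surjective, even rationally.
\end{thmB}

Theorem A follows from a general statement: rationally, actions on spheres are no better behaved than actions on Cantor sets.

\begin{thmC}
Let $H$ be a countable group of finite cohomological dimension, acting on a zero-dimensional compact metrizable space $X$. There is a topologically free, orientation preserving action of $\Gamma=H\times\Z/6$ on a sphere $S^n$ which contains $X$ as a closed $H$-invariant subset and has the following property. If the assembly map of $X\rtimes H$ is not rationally surjective (respectively, not rationally injective), then neither is that of $S^n\rtimes\Gamma$.
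\end{thmC}

Our actions are piecewise linear off a closed nowhere dense set, and along that set we only prove continuity. The conjecture for transversally smooth foliations with Hausdorff holonomy groupoid is not settled here.

\medskip
Let us describe the proof. We build a polyhedron $P$ with a proper action of $\Gamma$. A point of $P$ consists of a point $y$ of the universal space of $H$, a radius $r$, and the part of a point of $X$ that can be read within distance $r$ of $y$. Letting $r$ grow compactifies $P$ by a space $L\supset X$. Letting $r$ shrink joins different points of $X$, and this makes the compactification locally contractible. We then thicken $P$ to a manifold and take the double, which turns out to be a sphere.

The simplest choice for $L$ is the cone on $X$, and it gives Theorem B. The cone is equivariantly contractible, so its $K$-theory does not see $X$. For Theorem A we replace the segments of the cone by a telescope with a $\Z/6$-action. Its end is homotopically trivial, but the fixed point at this end is detected by equivariant $K$-theory. Smith theory prevents a group of prime order from playing this role.

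Several ingredients are borrowed. The passage from a compactification to a manifold rests on theorems of Bestvina and Mess \cite{BM} and of Ancel and Guilbault \cite{AG}. The idea of thickening an equivariant compactification comes from Farrell and Lafont \cite{FL}. The telescope is a variant of a construction of Conner and Floyd \cite{CF}, and its use follows Segal's localization argument \cite{Segal}. The Cantor action that we feed into Theorem C is essentially that of \cite{HLS}.

\medskip
\noindent{\bf Notations.}
Locally compact spaces are Hausdorff and second countable, and PL means piecewise linear. For a locally compact $\Gamma$-space $Y$ we write
$$
K_*(Y\rtimes\Gamma)=K_*(C_0(Y)\rtimes_r\Gamma),\qquad RK_*(Y\rtimes\Gamma)=K_*^{\rm top}(\Gamma;C_0(Y)),
$$
and $\mu_Y$ is the assembly map between them. The representation ring of a finite group $Q$ is $R(Q)$.

\section{Review of the assembly map}

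We use the following standard properties \cite{CE, Tu00}.
\begin{enumerate}
\item[(A1)] Both $RK_*$ and $K_*$ are functorial for $KK^\Gamma$-classes, and $\mu$ is natural. In particular, for $\Gamma=H\times Q$ with $Q$ finite, they are $R(Q)$-modules. If $Q$ acts trivially on $Y$, the assembly map of $Y\rtimes\Gamma$ is that of $Y\rtimes H$ tensored with $R(Q)$.
\item[(A2)] A closed invariant subset $F\subset Y$ gives a six-term exact sequence in $RK_*$. Call the pair $(Y,F)$ \emph{exact} if the sequence
$$0\to C_0(Y\setminus F)\rtimes_r\Gamma\to C_0(Y)\rtimes_r\Gamma\to C_0(F)\rtimes_r\Gamma\to0$$
is exact. In this case there is also a six-term sequence in $K_*$, and $\mu$ intertwines the two. When $\Gamma=H\times Q$, both are $R(Q)$-linear.
\item[(A3)] The map $\mu_Y$ is the assembly map of the groupoid $Y\rtimes\Gamma$. The assembly map of a groupoid is invariant under Morita equivalence.
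\end{enumerate}

\begin{lemma}\label{suspension}
Let a finitely generated group $\Gamma$ act topologically freely on a manifold $Y$. There is a bundle with fibre $Y$ over a closed surface $\Sigma_g$, carrying a two-dimensional $C^{\infty,0}$ foliation whose holonomy groupoid is Hausdorff and Morita equivalent to $Y\rtimes\Gamma$. If $Y=S^n$ with $n\geq5$ and the action preserves orientation, the total space is homeomorphic to $\Sigma_g\times S^n$.
\end{lemma}

\begin{proof}
Choose surjections $\pi_1\Sigma_g\to\mathbb F_g\to\Gamma$, and let $\widehat\Sigma$ be the corresponding Galois covering. Foliate $(\widehat\Sigma\times Y)/\Gamma$ by the images of the sets $\widehat\Sigma\times\{y\}$. No $\gamma\ne1$ has trivial germ at any point. So the holonomy groupoid is $(\widehat\Sigma\times\widehat\Sigma\times Y)/\Gamma$, which is Hausdorff, and its reduction to a fibre is $Y\rtimes\Gamma$.

The bundle is pulled back from a wedge of circles. Orientation preserving homeomorphisms of $S^n$ are isotopic to the identity \cite{Kirby}, so in the last case the bundle is trivial.
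\end{proof}

The next result is essentially known \cite{HLS, WY, BGW}. Appendix \ref{ghost} proves it in the form stated.

\begin{proposition}\label{cantor}
There are a finitely generated group $H$ of cohomological dimension at most $2$, a free action of $H$ on a zero-dimensional compact metrizable space $X$, and a class $\xi\in K_0(X\rtimes H)$ no nonzero multiple of which lies in the image of $\mu_X$.
\end{proposition}

\section{Compactifications with prescribed boundary}\label{compactification}

In this section $H$ and $X$ are as in Theorem C, $Q$ is a finite group and $\Gamma=H\times Q$.

\subsection{The boundary}

\begin{definition}
A $Q$-telescope is a finite dimensional, locally finite simplicial $Q$-complex $K$, together with a proper surjective invariant PL function $j:K\to[0,\infty)$ and a continuous family of equivariant maps $\rho_s:K\to K$, $s\geq0$, such that:
\begin{enumerate}
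\item[(T1)] $j^{-1}(0)$ is a single point $o$;
\item[(T2)] $j(\rho_sk)=\min(s,j(k))$, $\rho_s\rho_t=\rho_{\min(s,t)}$, and $\rho_sk=k$ when $s\geq j(k)$;
\item[(T3)] for each integer $i\geq1$, the inclusion $j^{-1}(i)\subset j^{-1}[i-1,i]$ is null-homotopic.
\end{enumerate}
\end{definition}

The half-line is a telescope for the trivial group. A telescope for $\Z/6$ is constructed in Appendix \ref{telescope}.

Fix a telescope $K$. Let $\overline K=K\cup\{\infty\}$ be its one-point compactification, and put $j(\infty)=\infty$ and $\rho_\infty={\rm id}$. We shall often use the following fact:
\begin{equation}\label{equi}
\text{the paths } [0,\infty]\to\overline K,\ s\mapsto\rho_sk\quad(k\in K),\text{ are equicontinuous.}
\end{equation}
Indeed, for $s\le a$ we have $\rho_sk=\rho_s(\rho_ak)$, and $\rho_ak$ stays in a compact set. For $s,s'\geq a$, the points $\rho_sk$ and $\rho_{s'}k$ either coincide or both lie in $\{j\geq a\}$, which has small diameter when $a$ is large.

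The boundary will be the finite dimensional compact metrizable $\Gamma$-space
$$
L=(X\times\overline K)/(X\times\{o\}).
$$
We denote its points by $[x,k]$ and the collapsed point by $o$. We identify $X$ with $X\times\{\infty\}\subset L$.

\subsection{The polyhedron}

As $H$ is countable and of finite cohomological dimension, it acts freely and simplicially on a contractible, finite dimensional, locally finite simplicial complex $\maE$. Fix a contraction $(c_t)_{t\in[0,1]}$ of $\maE$ from the identity to a point $y_0$.

\begin{lemma}\label{delta}
There is a proper PL function $\delta:\maE\to[1,\infty)$ such that, for all $y,y'\in\maE$, $h\in H$ and $t\in[0,1]$,
\begin{align}
\delta(c_ty)&\le\delta(y)+2,\label{d1}\\
\delta(hy)&\le\max\big(\delta(y),\delta(y'),\delta(hy')\big)+2.\label{d2}
\end{align}
\end{lemma}

\begin{proof}
Exhaust $\maE$ by finite full subcomplexes $\maE_1\subset\maE_2\subset\cdots$. Choose $\maE_{i+1}$ to contain the closed star of $\maE_i$, all the sets $c_t(\maE_i)$, and the finitely many translates $h\maE_i$ that meet $\maE_i$. The function $\nu(y)=\min\{i: y\in\maE_i\}$ satisfies both inequalities with $1$ in place of $2$. Let $\delta$ agree with $\nu$ on vertices and be affine on simplices. Then $\nu-1\le\delta\le\nu$, and the lemma follows.
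\end{proof}

Taking $y'=y_0$ in \eqref{d2}, for $h$ and for $h^{-1}$, gives constants $C_h$ with
\begin{equation}\label{d3}
|\delta(hy)-\delta(y)|\le C_h\qquad(y\in\maE).
\end{equation}

A countable separating family of clopen sets realizes $X$ as a closed invariant subset of $\{0,1\}^{H\times\N}$, where $(gx)(h,i)=x(g^{-1}h,i)$. Define a polyhedron and a family of finite \emph{windows} by
\begin{align*}
B&=\{b=(y,r,k)\in\maE\times[1,\infty)\times K:\ j(k)\le r\},\\
D(y,r)&=\{(h,i)\in H\times\N:\ \delta(h^{-1}y)<r,\ i<r\}.
\end{align*}
The group $H$ acts on $B$ through $y$, and $Q$ acts through $k$. Note that $b\to\infty$ in $B$ if and only if $r+\delta(y)\to\infty$.

\begin{definition}
The space $P$ is the quotient of $X\times B$ in which $(x,b)$ and $(x',b)$ are identified whenever $k=o$, or $x$ and $x'$ agree on $D(y,r)$. Its points are written $[x,b]$.
\end{definition}

Equivalently, $P$ is the image of the proper map $(x,b)\mapsto\big(b,(\theta_{h,i}(b)\,x(h,i))_{h,i}\big)$, where
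$$
\theta_{h,i}(b)=\max\big(0,\min(j(k),\ r-\delta(h^{-1}y),\ r-i)\big).
$$
These functions are PL, and locally only finitely many are nonzero. So, locally over $B$, the space $P$ is a finite union of graphs of PL maps. It is therefore a locally compact polyhedron of dimension $\dim B$. The diagonal action of $\Gamma$ on $P$ is PL and proper, and $H$ acts freely.

The following rule for producing homotopies is immediate from the definition.
\begin{quote}
$(*)$ A homotopy $b\mapsto b_t=(y_t,r_t,k_t)$ induces a homotopy $[x,b]\mapsto[x,b_t]$, provided that $k_t=o$ whenever $k=o$, and that $D(y_t,r_t)\subset D(y,r)$ whenever $k_t\ne o$.
\end{quote}
For instance, the maps $\rho_s$ deform $P$ onto $\{k=o\}=\maE\times[1,\infty)$. Hence $P$ is contractible.

\subsection{The compactification}

Define the \emph{level} $\ell$ and the \emph{view} $\pi:X\times B\to L$ by
$$
\ell(b)=\min\big(j(k),\sqrt r/\delta(y)\big),\qquad \pi(x,b)=[x,\rho_{\ell(b)}k]=[x,\rho_{\sqrt r/\delta(y)}k].
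$$
Fix a metric $d$ on $L$.

\begin{lemma}\label{asymptotic}
As $b\to\infty$, uniformly in $x$ and $x'$:
\begin{enumerate}
\item $d(\pi(x,b),\pi(x',b))\to0$ whenever $[x,b]=[x',b]$;
\item $d(\pi(\gamma x,\gamma b),\gamma\pi(x,b))\to0$ for each $\gamma\in\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\ell(b)$ is small, both views are close to $o$. If $\ell(b)\geq\epsilon$, then $k\neq o$ and $\delta(y)\le\sqrt r/\epsilon$. Hence $r\to\infty$, and by \eqref{d3} the window $D(y,r)$ eventually contains any given finite set. So $x$ and $x'$ are close.

(2) The view is $Q$-equivariant. Let $h\in H$. By \eqref{d3}, the numbers $\sqrt r/\delta(y)$ and $\sqrt r/\delta(hy)$ become close in $[0,\infty]$: their ratio tends to $1$ if $\delta(y)\to\infty$, and both tend to $\infty$ if $\delta(y)$ stays bounded. Now apply \eqref{equi}.
\end{proof}

Let $U$ be a locally compact $\Gamma$-space with a proper equivariant surjection onto $P$. A \emph{lift} of $u\in U$ is a point $\hat u\in X\times B$ with the same image in $P$. Let $\widehat U$ be the space of pairs $(u,\hat u)$, and $\widehat U^+$ its one-point compactification. The graph of $\pi$, together with $\{\infty\}\times L$, is a compact subset of $\widehat U^+\times L$. Collapsing the fibres of $\widehat U\to U$ is a closed equivalence relation on it, by Lemma \ref{asymptotic}(1). The quotient is a compact metrizable space
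$$
\overline U=U\sqcup L .
$$
A sequence $u_m\in U$ converges to $z\in L$ if and only if it leaves every compact subset of $U$ and $\pi(\hat u_m)\to z$ for one, or equivalently every, choice of lifts.

The open set $U$ is dense in $\overline U$, because $\pi(x,y_0,r,k)=[x,k]$ for large $r$. By Lemma \ref{asymptotic}(2), $\Gamma$ acts on $\overline U$ by homeomorphisms. The level extends to a continuous function $\ell:\overline U\to[0,\infty]$, with $\ell[x,k]=j(k)$ on $L$.

\begin{proposition}\label{LC}
Every neighbourhood $\maO$ in $\overline P$ of a point $z\in L$ contains a neighbourhood $\maO'$ of $z$ such that the inclusion $\maO'\cap P\to\maO\cap P$ is null-homotopic.
\end{proposition}

\begin{proof}
Suppose first that $z=o$. The traces on $P$ of a basis of neighbourhoods are the sets $\{\ell<\epsilon,\ r+\delta(y)>R\}$, and each of them is contractible. Indeed, slide $k$ to $o$ along $\rho_s$, increase $r$ by $R$, contract $y$ to $y_0$, and move $r$ linearly to $R+1$.

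Now let $z=[x_0,k_0]$ with $k_0\ne o$. Let $A$ be a clopen neighbourhood of $x_0$, and let $N$ be an open neighbourhood of $k_0$ in $\overline K$ on which $j\geq\epsilon>0$. Put
$$
\maO(A,N,R)=\{[x,b]:\ x\in A,\ \rho_{\ell(b)}k\in N,\ r>R\}.
$$
On this set $\delta(y)\le\sqrt r/\epsilon$, so for large $R$ the condition $x\in A$ does not depend on the representative. These sets are the traces on $P$ of a basis of neighbourhoods of $z$. Fix one of them.

Choose an open set $N_1$ with $k_0\in N_1\subset N$, and a number $s_1>0$, such that:
\begin{enumerate}
\item[(i)] $\rho_s(N_1\cap K)\subset N$ for $s\geq s_1$;
\item[(ii)] $\rho_{s_1}(N_1\cap K)$ contracts to a point inside $N\cap\{j\le s_1\}$.
\end{enumerate}
If $k_0\in K$, take for $N_1$ a small contractible neighbourhood, and take $s_1$ large. If $k_0=\infty$, take an integer $s_1$ with $\{j\geq s_1-1\}\subset N$, put $N_1=\{j>s_1\}$, and use (T3).

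Next choose $r_1>\max(R,s_1,s_1^2\delta(y_0)^2)$. Let $A_1\subset A$ be a clopen neighbourhood of $x_0$ whose points agree with $x_0$ on $D(y_0,r_1)$. Let $N_2$ be an open neighbourhood of $k_0$ with closure in $N_1$. We show that, for large $R_1>r_1+2$, the set $\maO(A_1,N_2,R_1)$ contracts inside $\maO(A,N,R)$. Take a point $[x,y,r,k]$ in it, and write $\ell$ for its level.

\medskip\noindent{\bf Step 1}: Slide $k$ along $\rho_s$ to $k'=\rho_\ell k\in N_2$. The window and the view do not change. Now $j(k')=\ell\le\sqrt r/\delta(y)$.

\medskip\noindent{\bf Step 2}: Lower $r$ to $r-2$, and then move $y$ along $c_ty$ to $y_0$. We stay in $B$, since $\ell\le\sqrt r\le r-2$. If $\delta(h^{-1}c_ty)<r-2$, then \eqref{d1} and \eqref{d2} give
$$
\delta(h^{-1}y)\le\max\big(\delta(y)+2,\ \delta(h^{-1}c_ty)\big)+2<r,
$$
because $\delta(y)+4\le\sqrt r/\epsilon+4<r$ for large $R_1$. Thus $D(c_ty,r-2)\subset D(y,r)$, and $(*)$ applies. By \eqref{d1}, the level $\ell'$ at any stage of this step satisfies
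$$
\frac1\ell\le\frac1{\ell'}\le\frac{\sqrt r/\ell+2}{\sqrt{r-2}} .
$$
Since $\ell\geq\epsilon$, the difference $1/\ell'-1/\ell$ tends to $0$ uniformly as $R_1\to\infty$. By \eqref{equi}, the point $\rho_{\ell'}k'$ stays in $N_1$ when $R_1$ is large.

\medskip\noindent{\bf Step 3}: Slide $k'$ to $\rho_{s_1}k'$, and then lower the radius to $r_1$. The windows only shrink. The radius stays at least $r_1$, so the $K$-component of the view is always $\rho_sk'$ for some $s\geq s_1$. It lies in $N$ by (i).

\medskip\noindent{\bf Step 4}: We have reached the point $[x,y_0,r_1,\rho_{s_1}k']$. By the choice of $A_1$, it equals $[x_0,y_0,r_1,\rho_{s_1}k']$. Keep $x_0$, $y_0$ and $r_1$ fixed, and apply the contraction (ii) to the last coordinate. Throughout this step the $K$-component of the view is that coordinate, so it stays in $N$.
\end{proof}

\section{Actions on spheres}

\subsection{Statement of the theorem}

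We keep the notations of Section \ref{compactification}.

\begin{theorem}\label{sphere}
There is a PL manifold $U$ with a PL action of $\Gamma$ and a proper equivariant surjection $U\to P$, such that $M=\overline U$ is homeomorphic to a sphere $S^n$, $n\geq5$. The action of $\Gamma$ on $M$ is topologically free and preserves orientation.
\end{theorem}

Recall that a closed subset of a compact ANR is a \emph{$Z$-set} if the space can be instantly homotoped off it. We need the following two results.

\begin{theorem}[{\cite[Proposition 2.1]{BM}}]\label{BM}
Let $Y$ be a finite dimensional compact metrizable space. Let $Z\subset Y$ be closed with empty interior, and suppose that $Y\setminus Z$ is an ANR. Suppose also that, for each $m\geq0$, every neighbourhood $\maO$ of a point of $Z$ contains a neighbourhood $\maO'$ of that point such that all maps $S^m\to\maO'\setminus Z$ are null-homotopic in $\maO\setminus Z$. Then $Y$ is an ANR and $Z$ is a $Z$-set in $Y$.
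\end{theorem}

\begin{theorem}[\cite{AG}]\label{AG}
Let $Y$ be a compact ANR, and let $Z\subset Y$ be a $Z$-set whose complement is an open manifold of dimension $n\geq5$. Then the double of $Y$ along $Z$ is a closed $n$-manifold.
\end{theorem}

\subsection{Proof of Theorem \ref{sphere}}

\noindent{\bf Step 1}: \emph{Thickening.} Choose a proper PL embedding $\iota$ of the polyhedron $P/H$ in some $\C^a$, $a\geq2$. The map $p\mapsto(\iota(qp))_{q\in Q}$ embeds $P/H$ equivariantly in the permutation representation $(\C^a)^Q$.

Take a locally finite triangulation of $(\C^a)^Q$ with $P/H$ as a subcomplex. Intersect its $Q$-translates and subdivide barycentrically. This gives an invariant triangulation in which $P/H$ is a full subcomplex. Let $f$ be the simplicial map to $[0,1]$ which is $0$ on the vertices of $P/H$ and $1$ on the other vertices. Then $W_0=f^{-1}[0,1/2]$ is an invariant PL manifold with boundary. Retraction along join lines is a proper equivariant map $W_0\to P/H$, and $W_0$ deforms onto $P/H$ within the fibres of this map.

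Let $W_1\to W_0$ be the pull-back of the covering $P\to P/H$, and put $W=W_1\times[-1,1]$. This is a PL $\Gamma$-manifold with boundary, of dimension $n\geq5$, with $P\subset\Int W$. It has a proper equivariant retraction onto $P$, and $\Int W$ deforms onto $P$ within the fibres. Hence $\Int W$ is the product of a contractible open PL manifold with a line. By Stallings' theorem \cite{Stallings}, $\Int W\cong\R^n$.

\medskip\noindent{\bf Step 2}: \emph{The compactification of $W$.} The space $\overline W=W\sqcup L$ is finite dimensional, being a countable union of compact sets of bounded dimension. The subset $Z=\partial W\cup L$ is closed and has empty interior.

The last hypothesis of Theorem \ref{BM} is clear at points of $\partial W$. At $z\in L$, the preimages of the neighbourhoods of $z$ in $\overline P$ form a basis of neighbourhoods in $\overline W$. Take $\maO'\subset\maO$ as in Proposition \ref{LC}. A sphere in $\Int W$ lying over $\maO'$ deforms within the fibres into $\maO'\cap P$, and then contracts in $\maO\cap P$. So $\overline W$ is an ANR and $Z$ is a $Z$-set. In particular $\overline W$ is homotopy equivalent to $\Int W$, hence contractible.

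\medskip\noindent{\bf Step 3}: \emph{Doubling.} Let $U$ be the double of $W$ along $\partial W$. Then $M=\overline U$ is the double of $\overline W$ along $Z$. By Theorem \ref{AG}, it is a closed $n$-manifold. Collapsing one copy of the contractible ANR $\overline W$ is a homotopy equivalence from $M$ to the one-point compactification of $\Int W$, which is $S^n$. By the topological Poincar\'e theorem \cite{Newman}, $M\cong S^n$.

\medskip\noindent{\bf Step 4}: \emph{The action.} An element $(h,q)$ with $h\ne1$ has no fixed point in $U$, because $h$ has none in $\maE$. The fixed set in $W_0$ of an element $q\neq1$ of $Q$ lies in a proper linear subspace. As $U$ is dense in $M$, the action is topologically free. Finally, $\Gamma$ preserves the orientation that $\Int W$ inherits from $(\C^a)^Q$. \qed

\section{The Higson-Roe sequence of the sphere}

The groups we work with are not exact, so the exactness of the pair $(M,L)$ has to be proved. The point is that, far out, each orbit in $U$ is modelled on a slowly varying family of orbits in $L$.

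\begin{proposition}\label{exact}
For every open invariant subset $M'\subset M$, the pair $(M',M'\cap L)$ is exact.
\end{proposition}

\begin{proof}
The intersection of two closed ideals is their product, so it suffices to treat $M'=M$. Crossed products by finite groups preserve exact sequences, so it suffices to treat the action of $H$.

Let $a=\sum_{g\in F}a_gu_g$, with $F\subset H$ finite and $a_g\in C(M)$. Its reduced norm is $\sup_{\omega\in M}\|\lambda_\omega(a)\|$, where $\lambda_\omega(a)$ acts on $\ell^2H$ by
$$
(\lambda_\omega(a)v)(h)=\sum_{g\in F}a_g(h^{-1}\omega)\,v(hg).
$$
We must show that the distance from $a$ to $C_0(U)\rtimes_rH$ is at most $\|a|_L\|$.

Let $\epsilon>0$. By \eqref{equi}, we can cover $[0,\infty]$ by finitely many open intervals $J_i$ such that
$$
\big|a_g[x,\rho_sk]-a_g[x,\rho_{s'}k]\big|<\epsilon\qquad(s,s'\in J_i,\ x\in X,\ k\in K,\ g\in F).
$$
Choose points $s_i\in J_i$, and continuous functions $\phi_i\geq0$ supported in $J_i$ with $\sum\phi_i^2=1$. Choose also $e\in C_c(U)$, $0\le e\le1$, such that
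$$|a_g(u)-a_g(\pi(\hat u))|<\epsilon$$
for all $g\in F$, all $u\in U$ with $e(u)\neq1$, and all lifts $\hat u$. Put
$$
f_i=(1-e)\,(\phi_i\circ\ell)\in C(M),\qquad a'=\sum_if_i\,a\,f_i .
$$
On $L$, the $f_i$ are invariant and $\sum f_i^2=1$. So $a-a'$ is a finite sum with coefficients in $C_0(U)$, and $\lambda_\omega(a')=\lambda_\omega(a)$ for $\omega\in L$.

Now let $\omega\in U$ have the lift $(x,y,r,k)$, and put $z_i=[x,\rho_{s_i}k]\in L$. The point $h^{-1}\omega$ has the lift $(h^{-1}x,h^{-1}y,r,k)$, whose view is $[h^{-1}x,\rho_{\ell(h^{-1}\omega)}k]$. Therefore
$$
f_i(h^{-1}\omega)\neq0\quad\Longrightarrow\quad|a_g(h^{-1}\omega)-a_g(h^{-1}z_i)|<2\epsilon .
$$
Write $T_i=\lambda_\omega(f_i)$. These are positive diagonal operators with $\sum T_i^2\le1$. The difference
$$\lambda_\omega(a')-\sum_iT_i\,\lambda_{z_i}(a)\,T_i$$
is a sum of $|F|$ weighted translations, with weights bounded by $2\epsilon$. Moreover $\|\sum_iT_i\lambda_{z_i}(a)T_i\|\le\max_i\|\lambda_{z_i}(a)\|\le\|a|_L\|$. Hence $\|a'\|\le\|a|_L\|+2\epsilon|F|$.
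\end{proof}

\begin{proof}[Proof of Theorem C]
Let $Q=\Z/6$, let $\chi$ generate its character group, and put $V=\chi^2\oplus\chi^3$. By Lemma \ref{CFlemma}, there is a $Q$-telescope $K$ with an equivariant map $\sigma:K\setminus\{o\}\to S(V)$ to the unit sphere of $V$. Let $M$ be the sphere given by Theorem \ref{sphere}. Consider the Euler class
$$
\Phi=[\Lambda^{\rm ev}V]-[\Lambda^{\rm odd}V]=(1-\chi^2)(1-\chi^3)\in R(Q).
$$
It does not vanish on a generator of $Q$, so all its powers are nonzero.

Let $U'\subset U$ be the open set where $k\ne o$. Put $L'=L\setminus\{o\}=X\times(\overline K\setminus\{o\})$ and $M'=U'\cup L'$. A point with $k=o$ has view $o$, so $M'$ is open in $M$. By Proposition \ref{exact}, the pair $(M',L')$ is exact. We make two observations.

First, $\sigma$ induces a $\Gamma$-equivariant map $U'\to S(V)$. Clifford multiplication by this map is an equivariant isomorphism between the bundles $U'\times\Lambda^{\rm ev}V$ and $U'\times\Lambda^{\rm odd}V$. Hence
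\begin{equation}\label{kill}
\Phi\cdot K_*(U'\rtimes\Gamma)=0,\qquad\Phi\cdot RK_*(U'\rtimes\Gamma)=0 .
\end{equation}

Second, $k\mapsto\sigma(k)/j(k)$ extends to a proper equivariant map $\overline K\setminus\{o\}\to V$ which sends $\infty$ to $0$. Pull back the Bott class of $V$ by this map and tensor with $C(X)$. This gives $\beta\in KK^\Gamma(C(X),C_0(L'))$. Its composition with restriction to $X\subset L'$ is multiplication by $\Phi$.

Let $\xi$ belong to $K_*(X\rtimes H)$ or to $RK_*(X\rtimes H)$, and regard it as the class $\xi\otimes1$ for $X\rtimes\Gamma$, as in (A1). By \eqref{kill}, the boundary map of $(M',L')$ vanishes on $\Phi\cdot\beta_*\xi$. So this class lifts to a class $\xi'$ over $M'$. Let $\tilde\xi$ be the image of $\xi'$ over $M$. Then
\begin{equation}\label{restr}
\tilde\xi|_X=\xi\otimes\Phi^2 .
\end{equation}

Suppose that $\xi\in K_*(X\rtimes H)$ has no nonzero multiple in the image of $\mu_X$. If $m\tilde\xi$ lies in the image of $\mu_M$, then by \eqref{restr} and naturality $m\xi\otimes\Phi^2$ lies in $({\rm Im}\,\mu_X)\otimes R(Q)$. Comparing the coefficients of a character that occurs in $\Phi^2$ gives $m=0$. So $\mu_M$ is not rationally surjective.

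Suppose instead that $\xi\in RK_*(X\rtimes H)$ has infinite order and $\mu_X(\xi)=0$. Then $\mu_{M'}(\xi')$ restricts to zero on $L'$, so it comes from $U'$. By \eqref{kill}, $\mu_{M'}(\Phi\xi')=0$, and hence $\mu_M(\Phi\tilde\xi)=0$. But $\Phi\tilde\xi$ restricts on $X$ to $\xi\otimes\Phi^3$, which has infinite order. So $\mu_M$ is not rationally injective.
\end{proof}

\begin{proof}[Proof of Theorem A]
Apply Theorem C to the data of Proposition \ref{cantor}. The proof above gives a class $\tilde\xi\in K_0(S^n\rtimes\Gamma)$ of infinite order modulo the image of the assembly map. By \eqref{HR}, its image in $S_1(S^n\rtimes\Gamma)$ has infinite order. Lemma \ref{suspension} and (A3) give the foliation.
\end{proof}

\begin{proof}[Proof of Theorem B]
Take $H$, $X$ and $\xi$ from Proposition \ref{cantor}. Apply Theorem \ref{sphere} with $Q=1$ and $K=[0,\infty)$, so that $L\setminus\{o\}=X\times(0,\infty]$. Put
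$$
M'=M\setminus\{o\},\qquad M^\circ=M'\setminus X=U\cup\big(X\times(0,\infty)\big).
$$
Then $M^\circ$ is an open subset of a sphere, and $H$ acts freely on it.

The pair $(M',X)$ is exact. Indeed, let $a\in C_0(M')\rtimes_rH$ restrict to zero on $X$. Its restriction to $X\times(0,\infty]$ is a function with values in $C(X)\rtimes_rH$ which vanishes at $\infty$. This restriction therefore lifts to some $a_1\in C_0(M^\circ)\rtimes_rH$. By Proposition \ref{exact}, $a-a_1$ lies in $C_0(U)\rtimes_rH$.

So we have a class $\partial\xi\in K_1(M^\circ\rtimes H)$. By naturality of boundary maps, its restriction to the closed subset $X\times(0,\infty)$ is, up to sign, the Bott suspension of $\xi$. Suspension commutes with assembly. Hence no nonzero multiple of $\partial\xi$ lies in the image of $\mu_{M^\circ}$. Now apply Lemma \ref{suspension} and (A3). The leaves have trivial holonomy because the action is free.
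\end{proof}

\appendix

\section{The Conner-Floyd telescope}\label{telescope}

\begin{lemma}\label{CFlemma}
For $Q=\Z/6$ and $V=\chi^2\oplus\chi^3$, there is a $Q$-telescope $K$ with an equivariant map $K\setminus\{o\}\to S(V)$.
\end{lemma}

\begin{proof}
After normalization, $(z,w)\mapsto(z^4,w^3)$ is an equivariant self-map of $S(V)\cong S^3$ of degree $12$. The group $Q$ preserves orientation and acts freely where $zw\ne0$. Modifying the map on the six translates of a small ball therefore changes its degree by any multiple of $6$. So there is an equivariant self-map of degree zero, as in \cite{CF}.

By equivariant simplicial approximation, there are invariant triangulations $A_1,A_2,\dots$ of $S(V)$ and null-homotopic equivariant simplicial maps $f_i:A_{i+1}\to A_i$. Put $A_0=\{o\}$, and let $f_0$ be constant. Let $K_i$ be the subcomplex of the join $A_{i+1}*A_i$ formed by $A_i$ and the simplices $\tau*f_i(\tau)$, for $\tau$ a simplex of $A_{i+1}$. Glue the $K_i$ along the $A_i$ to obtain $K$.

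For a point $k=(1-t)a+ta'$ of $K_i$, with $a'\in\tau$ and $a\in f_i(\tau)$, set
$$
j(k)=i+t,\qquad\rho_{i+s}k=(1-t)a+(t-s)f_i(a')+sa'\quad(0\le s\le t).
$$
Define $\rho_s$ for smaller values of $s$ by composition, and for larger ones as the identity. Properties (T1) and (T2) are immediate. Property (T3) holds because the inclusion $A_i\subset K_{i-1}$ is homotopic to $f_{i-1}$. Finally, $K_0$ is the cone on $S(V)$. The required map is $\rho_1$ followed by the radial projection $K_0\setminus\{o\}\to S(V)$.
\end{proof}

\section{The ghost projection}\label{ghost}

We prove Proposition \ref{cantor}, following \cite{HLS, WY, FW}.

Let $(\Theta_m)$ be an expander sequence of connected $D$-regular graphs, $D\geq3$, whose girths tend to infinity and whose ratios of diameter to girth are bounded \cite{LPS}. By Osajda's theorem \cite{Osajda}, after passing to a subsequence, the $\Theta_m$ embed isometrically in the Cayley graph of a finitely generated graphical small cancellation group $H$. This group has an aspherical presentation \cite{Gruber}. So it has cohomological dimension at most $2$, and in particular it is torsion-free. Let $S$ be its symmetric generating set, and regard each $\Theta_m$ as a subset of $H$.

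Let $X_0\subset\{0,1\}^H$ be the closure of the set of translates $h\Theta_m$. Each nonempty $x\in X_0$ spans a connected, isometrically embedded, $D$-regular subgraph. It is either a translate of some $\Theta_m$ or a tree. The translates are isolated points, and they form free orbits.

Choose a free action of $H$ on a zero-dimensional compact metrizable space $X_1$ \cite{HM}, and put $X=X_0\times X_1$. This is a free $H$-space, and it retracts equivariantly onto $\{\emptyset\}\times X_1$. So the assembly map of
$$X'=(X_0\setminus\{\emptyset\})\times X_1$$
is a direct summand of $\mu_X$, and it suffices to find the class for $X'$. Let $F\subset X'$ be the closed set where the first coordinate is a tree. Then $X'\setminus F\cong\bigsqcup_m H\times X_1$.

Let $e$ be the characteristic function of the compact open set $\{(x,x_1):1\in x\}$, and put
$$
T=\frac1D\sum_{s\in S}e\,u_s\,e\ \in\ C_0(X')\rtimes_rH .
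$$
In the regular representation at $(x,x_1)$, this is the normalized adjacency operator of the graph $x$. Its spectrum therefore lies in $[-1,\theta]\cup\{1\}$ for some $\theta<1$, and on trees the value $1$ does not occur. Let $p$ be the spectral projection of $T$ at $1$. It belongs to $C_0(X')\rtimes_rH$ and restricts to zero on $F$.

Fix $x_1\in X_1$. The regular representation at $(\Theta_m,x_1)$ takes values in the compact operators, so it defines a homomorphism ${\rm rk}_m:K_0(X'\rtimes H)\to\Z$. We have ${\rm rk}_m[p]=1$ for all $m$. On a class coming from $X'\setminus F$, on the other hand, ${\rm rk}_m$ vanishes for large $m$.

The map $\mu_F$ is bijective. To see this, fix an enumeration of $H$, and let $b(x)$ be the first element of the tree $x$. To the arrow $h$ with range $(x,x_1)$, assign the distance between $b(x)$ and $h\,b(h^{-1}x)$. These are two vertices of the tree $x$, so this defines a continuous function of conditionally negative type on $F\rtimes H$. It is locally proper, because $b$ is locally constant. By Tu's theorem \cite{Tu99}, a groupoid with such a function satisfies the Baum-Connes conjecture.

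Suppose now that $c[p]=\mu_{X'}(\eta)$ for an integer $c$. Then $\mu_F(\eta|_F)=0$, so $\eta|_F=0$. By the six-term sequence in $RK_*$, the class $\eta$ comes from $X'\setminus F$, and hence so does $c[p]$. Applying ${\rm rk}_m$ for large $m$ gives $c=0$. \qed

\end{document}
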